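\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Rd}{\mathbb R^d}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\bH}{\overline H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Alt}{Alt}

\begin{document}

\title[The exponent $2/3$ in stochastic homogenization]{The exponent $2/3$ in the stochastic homogenization of viscous Hamilton-Jacobi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

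\begin{abstract}
We prove that uniformly convex viscous Hamilton-Jacobi equations, driven by a time-independent Gaussian field with finite range of dependence, homogenize at the rate $\ep^{2/3}$ up to logarithms in every dimension $d\geq2$. This is the rate predicted in the plane by Kardar-Parisi-Zhang scaling. It holds for almost every slope outside the flat spot of the effective Hamiltonian, and locally uniformly in all such slopes if the medium is isotropic. A matching lower bound for an isotropic planar equation shows that the exponent in the uniform estimate is optimal. As an application, we obtain an error of order $t^{1/3}$, up to logarithms, in the quenched exponential moments of diffusions in random environments.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and informal summary of results}

The subject of this paper is the speed at which the equation
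\begin{equation}\label{e.VHJ}
u^\ep_t-\ep\,a\!\left(\frac x\ep\right)\Delta u^\ep+H\!\left(Du^\ep,\frac x\ep\right)=0\quad\mbox{in }\Rd\times(0,\infty)
\end{equation}
homogenizes. The coefficients are stationary random fields, and $H$ is convex in its first variable. Kosygina, Rezakhanlou and Varadhan~\cite{KRV} and Lions and Souganidis~\cite{LS} showed that the solutions of such equations converge to those of a deterministic equation
\begin{equation}\label{e.hom}
u_t+\bH(Du)=0\quad\mbox{in }\Rd\times(0,\infty).
\end{equation}
Armstrong and Tran~\cite{AT} gave a proof under weaker hypotheses, which they designed to be a starting point for error estimates.

Such estimates were obtained by Armstrong and Cardaliaguet~\cite{AC}, following work on first-order equations by Armstrong, Cardaliaguet and Souganidis~\cite{ACS}. For the metric problem they give, up to logarithms, an error $\ep^{1/2}$ on one side and $\ep^{1/3}$ on the other. The exponents stated there for the cell problem and the initial-value problem are smaller. The results of~\cite{AC} require $H(p,y)\geq H(0,y)$, which excludes a random drift, and the removal of this condition is posed there as a problem. For Brownian motion in an isotropic Poissonian potential, Sznitman~\cite{Sz} had reached the exponent $1/2$ on both sides. Matic and Nolen~\cite{MN} gained a logarithm in the variance for a class of first-order equations.

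The exponent $1/2$ is what concentration of measure provides, and it is not believed to be the true one. The scaling theory of Kardar, Parisi and Zhang~\cite{KPZ} predicts in the plane an error of order $t^{1/3}$ at microscopic time $t=1/\ep$, that is, the rate $\ep^{2/3}$. Bakhtin and Khanin~\cite{BK} discuss the corresponding conjectures for general Hamiltonians. There has been rapid progress on the analogous questions for percolation models. Basu, Sidoravicius and Sly~\cite{BSS} improved the variance bound by a power for rotationally invariant first-passage percolation; see also Armstrong and Bou-Rabee~\cite{AB}. According to the account in~\cite{LG}, very recent preprints of Armstrong and of Bou-Rabee, Yang and Zhang report convergence to the directed landscape for certain planar first- and last-passage models. For~\eqref{e.VHJ} we are not aware of a rate better than $\ep^{1/2}$ by a power.

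Here we prove the rate $\ep^{2/3}$ in all dimensions $d\geq2$, for a general uniformly convex Hamiltonian and without the condition $H(p,y)\geq H(0,y)$. We also prove a matching lower bound in the plane.

The main step is to show that \emph{approximate correctors grow at most like the square root of the distance}. We differentiate their covariance with respect to a translation of the medium. The derivative is an antisymmetric, short-range interaction between two copies of the optimally controlled diffusion. These may stay close to each other for a time of order $1/\ep$, but the total interaction is only of order $|\log\ep|^2$, because each encounter gives them a chance to become exchangeable. We then use correctors with nearby slopes as barriers, which confine the diffusion to a narrow tube. Disjoint tubes are independent, so the error is at most the square root of the width of the tube. A smaller error gives a narrower tube, and the fixed point of this iteration is the exponent $2/3$.

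Two ideas come from earlier work. Gaussian integration by parts for a spatial derivative, together with the cancellation of an antisymmetric term after two polymers meet, was used by Gu and Quastel~\cite{GQ} to prove that Brownian motion is invariant for the one-dimensional KPZ equation. In our setting there is in general no Hopf-Cole transform, the paths are not directed, and they interact at different times. Lemma~\ref{l.two} is the estimate that overcomes this. The use of curvature and of disjoint tubes to relate longitudinal and transversal fluctuations comes from first-passage percolation~\cite{NP,Ch,AD}.

\subsection{Statement of the main results}

Fix $d\geq2$, $N\geq1$ and $\Lambda\geq1$. Let $\xi$ be an $\R^N$-valued white noise on $\Rd$, let $k\in C_c^\infty(B_{1/2};\R^{N\times N})$, and set $g:=k*\xi$. This is a smooth stationary Gaussian field, and its covariance $\cR(z):=\E[g(z)g(0)^t]$ is supported in $B_1$. The coefficients are
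\[
a(y)=\mathsf a(g(y)),\qquad H(p,y)=\mathsf H(p,g(y)),
\]
where $\mathsf a$ and $\mathsf H$ are deterministic $C^2$ functions such that, for all $p\in\Rd$ and $\zeta\in\R^N$,
\begin{equation}\label{e.hyp}
\begin{gathered}
\Lambda^{-1}\leq\mathsf a(\zeta)\leq\Lambda,\qquad |D\mathsf a(\zeta)|\leq\Lambda,\qquad \Lambda^{-1}I_d\leq D_p^2\mathsf H(p,\zeta)\leq\Lambda I_d,\\
|\mathsf H(0,\zeta)|+|D_p\mathsf H(0,\zeta)|\leq\Lambda,\qquad |D_\zeta\mathsf H(p,\zeta)|\leq\Lambda(1+|p|^2).
\end{gathered}
\end{equation}
There is no smallness assumption.

We begin with the \emph{approximate cell problem}. For $p\in\Rd$, let $w^\ep(\cdot,p)$ be the bounded solution of
\begin{equation}\label{e.cell}
w^\ep-\ep\,a\!\left(\frac x\ep\right)\Delta w^\ep+H\!\left(p+Dw^\ep,\frac x\ep\right)=0\quad\mbox{in }\Rd.
\end{equation}
Homogenization means that $w^\ep(\cdot,p)\to-\bH(p)$; see Lemma~\ref{l.qual}. Put $\bH_*:=\min\bH$. The set $\{\bH=\bH_*\}$ is the \emph{flat spot}. Convergence there is governed by rare regions of the medium and can be very slow~\cite{ACS,AC}, so we exclude it. Since $\bH$ is convex, it is twice differentiable almost everywhere by Alexandrov's theorem. If the law of the equation is invariant under rotations, then $\bH$ is radial.

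\begin{thm}\label{t.cell}
Let $P\subseteq\{\bH>\bH_*\}$ and assume that either
\begin{enumerate}
\item[(i)] $P$ is a single point at which $\bH$ is twice differentiable, or
\item[(ii)] $P$ is compact and $\bH$ is radial.
\end{enumerate}
Then there is $C>0$ such that, for all sufficiently small $\ep>0$,
\[
\P\Big[\sup_{p\in P}\,\sup_{x\in B_1}\big|w^\ep(x,p)+\bH(p)\big|>C\ep^{2/3}|\log\ep|^5\Big]\leq\exp\big(-\tfrac12|\log\ep|^2\big).
\]
\end{thm}

The same exponent holds for the initial-value problem. Let $u_0$ satisfy $Du_0\in W^{1,\infty}(\Rd)$, and let $u^\ep$ and $u$ be the Lipschitz solutions of~\eqref{e.VHJ} and~\eqref{e.hom} with initial datum $u_0$. Then $u(\cdot,t)$ is semiconcave, and hence twice differentiable almost everywhere.

\begin{thm}\label{t.time}
Let $t_0>0$. Suppose that $u(\cdot,t_0)$ is twice differentiable at $x_0$, that $\bH$ is twice differentiable at $p:=Du(x_0,t_0)$, and that $\bH(p)>\bH_*$. Then there is a deterministic $C>0$ such that
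\[
\P\bigg[\limsup_{\ep\to0}\frac{|u^\ep(x_0,t_0)-u(x_0,t_0)|}{\ep^{2/3}|\log\ep|^7}\leq C\bigg]=1.
\]
\end{thm}

In periodic media and for quadratic Hamiltonians, Liu, Tran and Yu~\cite{LTY} obtained a sharp rate at points where $u$ is twice differentiable.

Our third result determines the exponent exactly for one isotropic equation.

\begin{thm}\label{t.sharp}
Let $d=2$ and $N=1$, and let $k\not\equiv0$ be nonnegative, radial and radially nonincreasing. Take
\[
a(y)=\frac1{2+\tanh g(y)},\qquad H(p,y)=a(y)\big(|p|^2-1\big).
\]
Then there are $C,c>0$ such that, for all sufficiently small $\ep>0$,
\[
c\,\ep^{2/3}|\log\ep|^{-76}\leq\E\Big[\sup_{1\leq|p|\leq2}\,\sup_{x\in B_1}\big|w^\ep(x,p)+\bH(p)\big|\Big]\leq C\ep^{2/3}|\log\ep|^5.
\]
\end{thm}

\begin{remark}
We record the limits of these results. The lower bound is found at a slope which depends on $\ep$ and at which the disorder is logarithmically weak. We do not prove it at a fixed slope, and we do not expect $2/3$ to be optimal for $d\geq3$. At the exceptional slopes of an anisotropic medium outside the flat spot, the proof gives only the exponent $1/2$. Finally, we use the Gaussian structure, the uniform convexity and the nondegenerate scalar diffusion, none of which is needed in~\cite{AC}.
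\end{remark}

\subsection{Quenched exponential moments of diffusions in random environments}

Let $\beta(y)\in\Rd$ and $V(y)\in\R$ be bounded $C^2$ functions of $g(y)$ with bounded derivatives. Let $Y$ be the diffusion with generator $a\Delta+\beta\cdot D$ started at the origin, and let $E$ denote expectation over $Y$ in a fixed environment. The associated Hamiltonian is
\[
H(p,y)=a(y)|p|^2-\beta(y)\cdot p-V(y).
\]
Its effective Hamiltonian governs the quenched large deviations of $Y$ in the potential $V$, as explained in~\cite[Section~6]{AT}.

\begin{cor}\label{c.ldp}
For almost every $p\in\{\bH>\bH_*\}$, and for every such $p$ if $\bH$ is radial, we have almost surely
\[
\log E\Big[\exp\Big(-p\cdot Y_t-\int_0^tV(Y_s)\,ds\Big)\Big]=t\bH(p)+O\big(t^{1/3}(\log t)^7\big)\quad\mbox{as }t\to\infty.
\]
\end{cor}

\subsection{Conventions}

The parameter $\delta>0$ is always small, and $\ell:=|\log\delta|$. Slopes range over bounded sets. The constants $C,c>0$ are deterministic. They may depend on the law of the medium and on the set of slopes, but not on $\delta$. Since the diffusion is nondegenerate, all solutions of the heterogeneous equations are classical. We use the Harnack inequality and interior estimates for linear equations~\cite{GT} without further reference.

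\subsection{Outline of the paper}

Section~\ref{s.cell} contains the basic facts about~\eqref{e.cell}. The square-root bound is proved in Section~\ref{s.growth} and is converted into Theorem~\ref{t.cell} in Section~\ref{s.rate}. Theorem~\ref{t.time} and Corollary~\ref{c.ldp} are proved in Section~\ref{s.time}, and Theorem~\ref{t.sharp} in Section~\ref{s.sharp}.

\section{The approximate cell problem and its optimal diffusion}\label{s.cell}

Since $Dg$ is unbounded, we need a gradient estimate which uses no regularity in $y$.

\begin{lem}\label{l.lip}
If $f\in C^2(B_2)$ satisfies $K^{-1}|Df|^2-K\leq\Delta f\leq K(1+|Df|^2)$, then $|Df|\leq C(K,d)$ in $B_1$.
\end{lem}

\begin{proof}
Testing the first inequality with the square of a cutoff gives $\int_{B_r(z)}|Df|^2\leq Cr^{d-2}$ whenever $B_{2r}(z)\subseteq B_2$. Subtract from $f$ its mean over $B_1$. By the John-Nirenberg inequality, $e^{c|f|}$ is then bounded in $L^1_{\rm loc}(B_2)$. For large $M$, both functions $e^{\pm Mf}$ are subsolutions of $-\Delta w\leq Cw$. The local maximum principle, which is valid with any positive integrability exponent, bounds $|f|$ in $B_{3/2}$. Now apply the interior gradient estimate for bounded solutions of equations with quadratic growth~\cite[Chapter~4]{LU}.
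\end{proof}

We mostly work at the microscopic scale. Let $v=v^\delta(\cdot,p)$ be the bounded solution of
\[
\delta v-a\Delta v+H(p+Dv,y)=0\quad\mbox{in }\Rd,
\]
and put
\[
m(y):=p\cdot y+v(y),\qquad \lambda(y)=\lambda_\delta(y,p):=-\delta v(y)=-w^\delta(\delta y,p).
\]
Thus $-a\Delta m+H(Dm,y)=\lambda$. The maximum principle and Lemma~\ref{l.lip} give
\begin{equation}\label{e.bounds}
\inf H(p,\cdot)\leq\lambda\leq\sup H(p,\cdot),\qquad |\lambda|+|Dm|+|\Delta m|\leq C.
\end{equation}
These bounds hold for every smooth function $g$. They yield existence, by cutting off $g$ and passing to the limit.

The difference of two functions with bounded gradients satisfies a linear equation with bounded drift. A diffusion with bounded coefficients, killed at rate $\delta$, travels a distance $R$ with probability at most $Ce^{-c\delta R}$. Therefore, if $f$ is bounded, $|Df|\leq C$ and $\delta f-a\Delta f+H(p+Df,y)=r(y)$, then
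\begin{equation}\label{e.comp}
|\delta v(y)-\delta f(y)|\leq\sup_{B_R(y)}|r|+Ce^{-c\delta R}\sup_{\Rd}|r|.
\end{equation}
This gives uniqueness. Together with~\eqref{e.bounds} it also gives
\begin{equation}\label{e.cont}
|\lambda_\delta(y,p)-\lambda_{\delta'}(y',p')|\leq C\big(\delta|y-y'|+|p-p'|+|\delta-\delta'|/\delta\big).
\end{equation}

\begin{lem}\label{l.qual}
There is a convex function $\bH$ with $c|p|^2-C\leq\bH(p)\leq C(1+|p|^2)$ such that, almost surely, $w^\ep(x,p)\to-\bH(p)$ locally uniformly in $(x,p)$. Moreover, there is almost surely a function $m_*\in C^2(\Rd)$ with $|Dm_*|\leq C$ and $-a\Delta m_*+H(Dm_*,y)=\bH_*$.
\end{lem}

\begin{proof}
For $a\equiv1$, the convergence is proved in~\cite[Section~4]{AT}. To meet the hypotheses there, replace $H$ by $\max\{H,C_1|p|^2-C_2\}$. For suitable constants this is independent of $y$ for large $|p|$ and, by~\eqref{e.bounds}, has the same solutions for slopes in a given ball. Its Lipschitz constant in $y\in B_1$ is at most $C\sup_{B_1}|Dg|$. This has all moments, so the weak coercivity condition of~\cite{AT} holds.

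For general $a$, apply this to $(H-\mu)/a$ with unit diffusion. Denote the solutions by $v_\mu^\delta$ and the effective Hamiltonian by $\bH_\mu$. The map $\mu\mapsto\bH_\mu(p)$ has difference quotients in $[-\Lambda,-\Lambda^{-1}]$, and we let $\bH(p)$ be its zero. For $\mu=\bH(p)$, use~\eqref{e.comp} with $f=v_\mu^\delta-\mu/\delta$. The remainder $r=(1-a)\delta v_\mu^\delta$ is bounded and tends to zero uniformly on $B_{R/\delta}$ for each $R$. This proves the convergence, and~\eqref{e.cont} makes it locally uniform in $p$. The function $\bH$ is convex because $p\mapsto v^\delta(y,p)$ is concave, and its growth follows from~\eqref{e.bounds}.

Finally, let $p$ minimize $\bH$ and take for $m_*$ a subsequential limit of $m-m(0)$ as $\delta\to0$.
\end{proof}

Set $b:=D_pH(Dm,\cdot)$ and $\cL:=-a\Delta+b\cdot D$. The \emph{optimal diffusion} $X$ is the one with generator $-\cL$. We denote by $\Gamma_x$ its expected occupation measure when it starts at $x$ and is killed at rate $\delta$. This measure has mass $1/\delta$. We use convexity in the following two forms.

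\begin{lem}\label{l.conv}
{\rm(a)} If $v'$ is the solution corresponding to another field $g'$, then
\begin{equation}\label{e.oneside}
v'(x)-v(x)\leq C\int\min\{|g'-g|,1\}\,d\Gamma_x.
\end{equation}
{\rm(b)} Let $\gamma:=1/(2\Lambda^2)$. If $-a\Delta f+H(Df,y)\leq\tilde\lambda(y)$, then
\begin{equation}\label{e.exp}
\cL e^{\gamma(m-f)}\geq\gamma(\lambda-\tilde\lambda)e^{\gamma(m-f)}.
\end{equation}
Consequently, for each $r>0$, with probability at least $1-e^{-\gamma r}$ the diffusion satisfies
\begin{equation}\label{e.path}
(m-f)(X_s)-(m-f)(X_0)+\int_0^s(\lambda-\tilde\lambda)(X_{s'})\,ds'\leq r\quad\mbox{for all }s\geq0.
\end{equation}
\end{lem}

\begin{proof}
Convexity and~\eqref{e.bounds} give $(\delta+\cL)(v'-v)\leq C\min\{|g'-g|,1\}$, which proves~(a). Uniform convexity gives $\cL(m-f)\geq\lambda-\tilde\lambda+|D(m-f)|^2/(2\Lambda)$, and~\eqref{e.exp} follows. Hence the exponential of $\gamma$ times the left side of~\eqref{e.path} is a positive supermartingale, and we apply the maximal inequality.
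\end{proof}

\section{Square-root growth of the approximate correctors}\label{s.growth}

\subsection{Antisymmetric interactions of two diffusions}

In this subsection the environment is fixed. Let $K\geq1$, let $a$ and $b$ be any locally Lipschitz coefficients with $K^{-1}\leq a\leq K$ and $|b|\leq K$, and let $\cL=-a\Delta+b\cdot D$. Let $X$ have generator $-\cL$ and be killed at a rate $\kappa(y)\in[0,K]$, and let $\Gamma_x$ be its expected occupation measure. Statements about $X_s$ include the requirement that the process is alive at time $s$. Assume that some $\psi\in C^2(\Rd)$ satisfies
\begin{equation}\label{e.lyap}
|D\psi|\leq K,\qquad(\cL+\kappa)e^\psi\geq K^{-1}e^\psi.
\end{equation}
Then $e^{\psi(X_s)+s/K}$ is a supermartingale, so
\begin{equation}\label{e.tail}
P_z[\psi(X_s)\geq h]\leq e^{\psi(z)-h-s/K}.
\end{equation}
Integrating in $s$, and using the strong Markov property for the last bound, we get
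\begin{equation}\label{e.occ}
\Gamma_z(\{\psi\geq h\})\leq K\min\big\{e^{\psi(z)-h},\,1+(\psi(z)-h)_+\big\},\qquad\Gamma_z(B_1(z'))\leq C.
\end{equation}

\begin{lem}\label{l.two}
Assume~\eqref{e.lyap}, and suppose that $\Gamma_x$ and $\Gamma_y$ have mass at most $T$, where $T\geq2$. Let $\cK$ be measurable with $\cK(z,z')=-\cK(z',z)$ and $|\cK(z,z')|\leq\mathbf 1_{\{|z-z'|\leq1\}}$. Then
\[
\Big|\iint\cK(z,z')\,\Gamma_x(dz)\,\Gamma_y(dz')\Big|\leq C(K,d)(\log T)^2.
\]
\end{lem}

\begin{proof}
We cut both paths at level sets of $\psi$. The interaction in each layer is then bounded by the decrease of a monotone quantity.

Put $l:=\log T+3K$ and $h_j:=\max\{\psi(x),\psi(y)\}-jl$ for $j\geq0$. Let $\tau_j$ be the first time at which $\psi(X)\leq h_j$, with $\tau_j=\infty$ if the process is killed first. Let $Q^j_z$ be the sub-probability law of $X_{\tau_j}$ under $P_z$, and $\Gamma_z^j$ the occupation measure during $[\tau_j,\tau_{j+1})$. Write $\|\cdot\|$ for total variation. The path which starts on $\{\psi=h_0\}$ must travel a distance $jl/K$ to reach $\{\psi\leq h_j\}$, and its expected maximal displacement is at most $CT$. Hence
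\begin{equation}\label{e.mass}
\sum_{j\geq0}\|Q_x^j\|\,\|Q_y^j\|\leq CT.
\end{equation}

\emph{Step 1. Distant layers.} The measure $\Gamma_x^j$ is carried by $\{\psi>h_{j+1}\}$ and has mass at most $Cl\|Q_x^j\|$, by~\eqref{e.occ}. For $i\geq j+2$, the same bound gives
\[
\Gamma_y^i(\{\psi\geq h_{j+1}-K\})\leq C\|Q_y^j\|e^{-(i-j-1)l}.
\]
By~\eqref{e.mass} and symmetry, the products $\Gamma_x^j\otimes\Gamma_y^i$ with $|i-j|\geq2$ contribute at most $Cle^{-l}T\leq Cl$ in total.

\emph{Step 2. Neighboring layers.} For a measure $\sigma$ on $\Rd\times\Rd$, let $\Alt\sigma$ be half the difference between $\sigma$ and its image under the exchange of the two variables. Set $\omega_j:=\Alt(Q_x^j\otimes Q_y^j)$. For $z,z'\in\{\psi\leq h_j\}$, define
\[
f_j(z,z'):=\int\cK\,d\big(\Gamma_z^j\otimes\Gamma_{z'}^j+\Gamma_z^j\otimes\Gamma_{z'}^{j+1}+\Gamma_z^{j+1}\otimes\Gamma_{z'}^j\big).
\]
This function is antisymmetric. By the strong Markov property, the terms not treated in Step~1 therefore add up to $\sum_j\int f_j\,d\omega_j$.

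Let $X$ and $X'$ be independent copies started at $z$ and $z'$, and consider the event
\[
A_{s,s'}:=\big\{s<\tau_{j+2},\ s'<\tau'_{j+2},\ |X_s-X'_{s'}|\leq1\big\}.
\]
Then $|f_j|\leq\iint P[A_{s,s'}]\,ds\,ds'$. Let $q_j(z,z')$ be the average of $P[A_{s,s'}]$ over $[0,3Kl]^2$. By~\eqref{e.tail} and~\eqref{e.occ}, the times outside this square contribute at most $Cle^{-l}$. Thus
\begin{equation}\label{e.fj}
|f_j|\leq Cl^2q_j+Cle^{-l}.
\end{equation}

\emph{Step 3. Encounters decrease $\|\omega_j\|$.} Write $Q=Q^{j+3}$. For each Borel set $S$, the function $w\mapsto Q_w(S)$ is a nonnegative solution of $(\cL+\kappa)u=0$ in $\{\psi>h_{j+3}\}$. If $\psi(w)>h_{j+2}$, this set contains $B_2(w)$. The Harnack inequality gives $c\in(0,\frac12]$ such that $Q_{w'}\geq cQ_w$ whenever $|w-w'|\leq1$. Since $Q_w\otimes Q_w$ is symmetric,
\[
\|\Alt(Q_w\otimes Q_{w'})\|\leq\|Q_w\otimes(Q_{w'}-cQ_w)\|\leq\|Q_w\|\big(1-c\|Q_w\|\big)\leq1-c.
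\]
Apply the Markov property to $X$ at $s\wedge\tau_{j+3}$ and to $X'$ at $s'\wedge\tau'_{j+3}$. Use the last bound on $A_{s,s'}$ and the bound $1$ on its complement, and average over $(s,s')$. The result is
\[
\|\Alt(Q_z\otimes Q_{z'})\|\leq1-cq_j(z,z').
\]
As $\omega_j$ is antisymmetric, $\omega_{j+3}=\int\Alt(Q_z\otimes Q_{z'})\,\omega_j(dz,dz')$. Consequently
\[
c\int q_j\,d|\omega_j|\leq\|\omega_j\|-\|\omega_{j+3}\|.
\]
The sum of the right side over $j$ is at most $3$. With~\eqref{e.fj} and~\eqref{e.mass}, this gives $\sum_j|\int f_j\,d\omega_j|\leq Cl^2$.
\end{proof}

\subsection{Differentiating along translations}

We write $\cD F$ for the Malliavin derivative of a functional $F$ of $\xi$, and $\mathbb D^{1,2}$ for the space of those $F\in L^2(\P)$ with $\E\|\cD F\|_{L^2(\Rd)}^2<\infty$. We use the following standard criterion~\cite[Chapter~5]{Bo}. A square integrable functional which is Lipschitz under the shifts $\xi\mapsto\xi+h$, $h\in L^2$, belongs to $\mathbb D^{1,2}$, and $\cD F$ represents its directional derivatives. For $y\in\Rd$, put $G_y(\xi):=G(\xi(\cdot+y))$.

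\begin{lem}\label{l.ward}
Let $F,G\in\mathbb D^{1,2}$ with $\E\|\cD G\|^2_{H^1(\Rd)}<\infty$. For $e\in\Rd$, set $\{F,G\}_e:=\langle\cD F,\partial_e\cD G\rangle_{L^2(\Rd)}$. Then $s\mapsto\E[FG_{se}]$ is $C^1$ and
\[
\frac d{ds}\E[FG_{se}]=-\E\big[\{F,G_{se}\}_e\big].
\]
\end{lem}

\begin{proof}
Let $F^n$ and $G^n$ be the symmetric kernels in the Wiener chaos expansions of $F$ and $G$. The kernel $G^n_{se}$ of $G_{se}$ is $G^n$ with $se$ subtracted from each argument, and $\E[FG_{se}]=\sum_nn!\langle F^n,G^n_{se}\rangle$. By symmetry, the derivative of the $n$th term is $-n\cdot n!\langle F^n,\partial_e^{(1)}G^n_{se}\rangle$, where $\partial_e^{(1)}$ acts on the first argument. The hypotheses say that $\sum n\cdot n!\|F^n\|^2$ and $\sum n\cdot n!\|\partial_e^{(1)}G^n\|^2$ are finite. So the differentiated series converges uniformly, and its sum is $-\E\langle\cD F,\partial_e\cD G_{se}\rangle$.
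\end{proof}

We return to $v=v^\delta(\cdot,p)$. By~\eqref{e.oneside}, $v(x)$ is Lipschitz under $L^2$ shifts of $\xi$. Its difference quotients in a direction $h$ are bounded and solve linear equations whose coefficients converge locally uniformly. They therefore converge to the bounded solution of
\[
(\delta+\cL)\dot v=\alpha\cdot(k*h),\qquad\alpha:=D\mathsf a(g)\Delta m-D_\zeta\mathsf H(Dm,g).
\]
Here $|\alpha|\leq C$ by~\eqref{e.bounds}. Thus $\cD v(x)=\int k(z-\cdot)^t\alpha(z)\,\Gamma_x(dz)$, which has $H^1$ norm at most $C/\delta$, and
\begin{equation}\label{e.bracket}
\{v(x),v(y)\}_e=\iint\alpha(z)\cdot\partial_e\cR(z-z')\alpha(z')\,\Gamma_x(dz)\,\Gamma_y(dz').
\end{equation}
Since $\cR(-z)=\cR(z)^t$, \emph{the integrand is antisymmetric in $(z,z')$}.

\subsection{The growth estimate}

Fix a compact set $\Sigma\subseteq\{\bH>\bH_*\}$ and put $c_0:=\frac14(\min_\Sigma\bH-\bH_*)$. We will apply Lemma~\ref{l.two} with $\psi=\gamma(m-m_*)$. In view of~\eqref{e.exp}, this requires a lower bound for $\lambda-\bH_*$.

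\begin{lem}\label{l.level}
For $p\in\Sigma$, we have $\P\big[\lambda\geq\bH_*+c_0\mbox{ in }B_{\delta^{-3}}\big]\geq1-Ce^{-c/\delta}$.
\end{lem}

\begin{proof}
Let $R$ be a large constant, and let $A$ be the event that $m_*$ exists and $\lambda\geq\bH_*+3c_0$ in $B_{R/\delta}$. By Lemma~\ref{l.qual}, $\P[A]\geq\frac12$ for small $\delta$. For $\xi\in A$, let $\Gamma'$ be the part of $\Gamma_0$ accumulated before the exit from $B_{R/\delta}$. The remaining part has mass at most $C\delta^{-1}e^{-cR}$. Up to the exit time,~\eqref{e.lyap} holds with $\psi=\gamma(m-m_*)$. As in~\eqref{e.occ}, $\Gamma'$ gives mass at most $C$ to each unit ball, and so $\int|k*h|^2\,d\Gamma'\leq C\|h\|_{L^2}^2$. By~\eqref{e.oneside} and the Cauchy-Schwarz inequality,
\[
\lambda(0;\xi+h)\geq\bH_*+3c_0-Ce^{-cR}-C\delta^{1/2}\|h\|_{L^2}.
\]
For $R$ large and $\|h\|_{L^2}\leq c\delta^{-1/2}$, this is at least $\bH_*+2c_0$. The Gaussian isoperimetric inequality now gives $\P[\lambda(0)<\bH_*+2c_0]\leq e^{-c/\delta}$. We conclude by stationarity,~\eqref{e.cont} and a union bound.
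\end{proof}

\begin{prop}[Square-root growth]\label{p.growth}
For $p\in\Sigma$ and $1\leq|x|\leq\delta^{-2}$,
\[
\P\big[|v^\delta(x,p)-v^\delta(0,p)|>C\ell^2|x|^{1/2}\big]\leq e^{-2\ell^2}.
\]
\end{prop}

\begin{proof}
On the event of Lemma~\ref{l.level}, increase the killing rate outside $B_{\delta^{-3}}$ to a large constant. Then~\eqref{e.lyap} holds in all of $\Rd$ with $\psi=\gamma(m-m_*)$. For $|y|\leq\delta^{-2}$, this changes $\Gamma_y$ by at most $Ce^{-c/\delta}$ in total variation. Hence Lemma~\ref{l.two} and~\eqref{e.bracket} give
\[
|\{v(y),v(y')\}_x|\leq C|x|\ell^2\quad\mbox{for }|y|,|y'|\leq\delta^{-2}.
\]
Off this event, the bound $C|x|\delta^{-2}$ holds.

Let $Z:=v(x)-v(0)$, so that $|Z|\leq C/\delta$. Lemma~\ref{l.ward}, with $F=Z^{2n-1}$, $G=v(0)$ and $e=x$, yields
\begin{align*}
\E[Z^{2n}]&=-(2n-1)\int_0^1\E\big[Z^{2n-2}\{v(x)-v(0),v(sx)\}_x\big]\,ds\\
&\leq Cn|x|\big(\ell^2\,\E[Z^{2n-2}]+(C/\delta)^{2n}e^{-c/\delta}\big).
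\end{align*}
For $n\leq\lceil\ell^2\rceil$ the last term in parentheses is at most $1$, and induction gives $\E[Z^{2n}]\leq(Cn|x|\ell^2)^n$. Apply Markov's inequality with $n=\lceil\ell^2\rceil$.
\end{proof}

\section{The rate of convergence: the proof of Theorem~\ref{t.cell}}\label{s.rate}

We keep the compact set $\Sigma$ of the previous section, and let $\overline\lambda_\delta(p)$ be a median of $\lambda_\delta(0,p)$. Given $\nu\in\Rd$ and $W\geq1$, we call an environment \emph{$(\nu,W)$-confining} if the killed optimal diffusion started at $0$ leaves the tube $\{y:\dist(y,\R\nu)\leq W\}$ with probability at most $\delta^2$. Every environment is $(\nu,C\ell/\delta)$-confining.

The first lemma converts confinement into a bound on fluctuations. It is the place where we need $d\geq2$.

\begin{lem}\label{l.tube}
Let $p\in\Sigma$, and suppose that the environment is $(\nu,W)$-confining with probability at least $1-\pi$. Then
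\[
\P\big[|\lambda_\delta(0,p)-\overline\lambda_\delta(p)|>C\delta\ell^2W^{1/2}\big]\leq8\pi+2e^{-2\ell^2}.
\]
\end{lem}

\begin{proof}
We may assume that $W\leq C\ell/\delta$. In a confining environment, $\Gamma_0$ gives mass at most $\delta$ to the complement of the tube. So if two confining environments agree on the tube, their values of $v(0)$ differ by at most $C\delta$, by~\eqref{e.oneside} applied in both directions.

Choose $x\perp\nu$ with $|x|=2W+3$, let $S:=\{y:\dist(y,\R\nu)\leq W+1\}$, and let $\xi'$ be an independent copy of $\xi$. The white noises
\[
\xi^1:=\mathbf 1_S\xi+\mathbf 1_{S^c}\xi',\qquad\xi^2:=\mathbf 1_S\xi'+\mathbf 1_{S^c}\xi
\]
are independent. The first produces the same field $g$ as $\xi$ on the tube. The second does so on the translate of the tube by $x$. Outside an event of probability $4\pi$, we therefore have
\[
|v(0;\xi^1)-v(0;\xi)|+|v(x;\xi^2)-v(x;\xi)|\leq C\delta.
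\]
By Proposition~\ref{p.growth}, $|v(0;\xi^1)-v(x;\xi^2)|\leq C\ell^2W^{1/2}$ outside an event of probability $4\pi+e^{-2\ell^2}$. These two variables are independent copies of $v(0)$. The lemma follows from the inequality $\P[|Z-\operatorname{med}Z|>r]\leq2\P[|Z-Z'|>r]$ for independent copies $Z,Z'$.
\end{proof}

The next lemma shows that the systematic error is no larger than the fluctuations.

\begin{lem}\label{l.bias}
Let $\delta_i:=2^{-i}\delta$. Suppose that $r_i\geq\delta_i$ and $\P[|\lambda_{\delta_i}(0,p)-\overline\lambda_{\delta_i}(p)|>r_i]\leq\delta_i^{2d+1}$ for all $i\geq0$. Then $|\overline\lambda_\delta(p)-\bH(p)|\leq C\sum_ir_i$.
\end{lem}

\begin{proof}
By stationarity and~\eqref{e.cont}, we have $|\lambda_\delta-\overline\lambda_\delta|\leq Cr_0$ in $B_{\delta^{-2}}$ with probability greater than $\frac12$. The function $f=v^\delta-\overline\lambda_\delta/\delta$ solves the equation with parameter $\delta/2$ up to the remainder $(\lambda_\delta-\overline\lambda_\delta)/2$. By~\eqref{e.comp}, $|\lambda_{\delta/2}(0)-\overline\lambda_\delta|\leq Cr_0$ on the same event. Hence $|\overline\lambda_{\delta/2}-\overline\lambda_\delta|\leq Cr_0$. Apply this to each $\delta_i$ and sum, noting that $\overline\lambda_{\delta_i}(p)\to\bH(p)$ by Lemma~\ref{l.qual}.
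\end{proof}

We treat the two cases of Theorem~\ref{t.cell} together. In case~(i), write $P=\{p_0\}$, let $\Sigma$ be a closed ball of small radius $\varrho$ centered at $p_0$, and set $\sigma(p):=|p-p_0|$. The only consequence of differentiability that we use is
\begin{equation}\label{e.curv}
|\bH(p)-\bH(p_0)-D\bH(p_0)\cdot(p-p_0)|\leq C|p-p_0|^2\quad\mbox{for }p\in\Sigma.
\end{equation}
In case~(ii), let $\Sigma\subseteq\{\bH>\bH_*\}$ be a compact annulus containing $P$, and set $\sigma:=0$.

\begin{prop}\label{p.rate}
With probability at least $1-e^{-\ell^2/2}$, we have for all $p\in\Sigma$ and $y\in B_{\delta^{-2}}$ that
\[
|\lambda_\delta(y,p)-\bH(p)|\leq C\ell^5\big(\delta^{2/3}+(\delta\sigma(p))^{1/2}\big).
\]
\end{prop}

Theorem~\ref{t.cell} is the special case $p\in P$, where $\sigma(p)=0$.

\begin{proof}
For $n\geq0$, put $\theta_n=\theta_n(\delta,p):=\delta^{(1-4^{-n})/3}+\sigma(p)$. These numbers satisfy
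\begin{equation}\label{e.theta}
\delta^{1/3}\leq\theta_{n+1}\leq\theta_n,\qquad\delta\theta_n\leq2\theta_{n+1}^4.
\end{equation}
Put also $\pi_n(\delta):=\delta^{-(4d+2)n}e^{-\ell^2}$. We claim that there are $M\geq1$ and $\delta_0>0$ such that, for all $n\geq0$, $\delta\leq\delta_0$ and $p\in\Sigma$,
\begin{equation}\label{e.ind}
\P\big[|\lambda_\delta(0,p)-\bH(p)|>M\ell^5(\delta\theta_n)^{1/2}\big]\leq\pi_n(\delta).
\end{equation}
In the proof of this claim, $C$ and $\delta_0$ do not depend on $n$ or $M$.

\emph{Step 1. The case $n=0$.} Lemma~\ref{l.tube} with $W=C\ell/\delta$ and $\pi=0$, followed by Lemma~\ref{l.bias}, gives
\begin{equation}\label{e.half}
\P\big[|\lambda_\delta(0,p)-\bH(p)|>C\ell^{5/2}\delta^{1/2}\big]\leq e^{-\ell^2}.
\end{equation}
This uses no property of $\bH$ other than $\bH(p)>\bH_*$. It proves~\eqref{e.ind} for $n=0$. In case~(i), it also proves~\eqref{e.ind} whenever $\theta_n\geq\varrho/2$, provided that $M$ is large.

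\emph{Step 2. Confinement.} Assume~\eqref{e.ind} for some $n$. Fix $p\in\Sigma$ and write $\theta:=\theta_{n+1}(\delta,p)$. We choose at most $2d$ neighboring slopes $q\in\Sigma$. In case~(i) we may assume that $\theta<\varrho/2$, and we take $q=p\pm\theta e_i$. In case~(ii) we take $q=(\cos\theta)p\pm(\sin\theta)|p|e$, where $e$ runs through an orthonormal basis of $p^\perp$. In both cases $\theta_n(\delta,q)\leq2\theta_n(\delta,p)$. By~\eqref{e.ind},~\eqref{e.theta} and~\eqref{e.cont}, outside an event of probability $C\delta^{-2d}\pi_n$ we have
\begin{equation}\label{e.nbr}
|\lambda_\delta(\cdot,q)-\bH(q)|\leq CM\ell^5\theta^2\quad\mbox{in }B_{\delta^{-2}}
\end{equation}
for all these $q$ and for $q=p$.

Fix such an environment, and let $X$ be the killed optimal diffusion for $p$ started at $0$. With probability at least $1-\delta^2$, it dies before time $3\ell/\delta$, stays in $B_{C\ell/\delta}$, and satisfies~\eqref{e.path} with $r=C\ell$ and $f(y)=q\cdot y+v^\delta(y,q)$ for each $q$. Inserting~\eqref{e.nbr} in~\eqref{e.path}, we find that throughout its life
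\[
(p-q)\cdot X_s\leq s\big(\bH(q)-\bH(p)\big)+CM\ell^6\theta^2/\delta.
\]
In case~(i), put $\nu:=D\bH(p_0)$. Then~\eqref{e.curv} gives $\bH(q)-\bH(p)=\nu\cdot(q-p)+O(\theta^2)$, and hence $|X_s+s\nu|\leq CM\ell^6\theta/\delta$. In case~(ii), put $\nu:=p$. Then $\bH(q)=\bH(p)$ and $(1-\cos\theta)|p\cdot X_s|\leq C\ell\theta^2/\delta$, and hence $|e\cdot X_s|\leq CM\ell^6\theta/\delta$ for each basis vector $e$. In both cases the environment is $(\nu,W)$-confining with
\[
W=CM\ell^6\theta/\delta.
\]

\emph{Step 3. Closing the induction.} Lemma~\ref{l.tube} now gives
\begin{equation}\label{e.fluc}
\P\big[|\lambda_\delta(0,p)-\overline\lambda_\delta(p)|>CM^{1/2}\ell^5(\delta\theta_{n+1})^{1/2}\big]\leq C\delta^{-2d}\pi_n(\delta)\leq\delta^{2d+1}\pi_{n+1}(\delta).
\end{equation}
There is nothing to prove unless $\pi_{n+1}(\delta)\leq1$, that is, $\ell\geq(4d+2)(n+1)$. This inequality persists when $\delta$ decreases, and so does the condition $\theta_{n+1}<\varrho/2$. We may therefore use~\eqref{e.fluc} at every scale $2^{-i}\delta$ in Lemma~\ref{l.bias}, and we obtain
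\[
|\overline\lambda_\delta(p)-\bH(p)|\leq CM^{1/2}\ell^5(\delta\theta_{n+1})^{1/2}.
\]
Together with~\eqref{e.fluc}, this is~\eqref{e.ind} for $n+1$, once $M$ is so large that $2CM^{1/2}\leq M$.

\emph{Step 4. Conclusion.} Take $n=\lceil\log\ell\rceil$. Then $\theta_n\leq C\delta^{1/3}+\sigma(p)$ and $\pi_n\leq e^{-\ell^2+C\ell\log\ell}$. By~\eqref{e.cont}, a union bound over $\delta^{-C}$ pairs $(y,p)$ finishes the proof.
\end{proof}

\section{The initial-value problem: the proof of Theorem~\ref{t.time}}\label{s.time}

In this section $\delta=\ep$. Comparison with $u_0\pm Ct$ gives $|u_t^\ep|\leq C$, and Lemma~\ref{l.lip}, applied at the microscopic scale, then gives $|Du^\ep|\leq C$. Existence and uniqueness of the Lipschitz solution follow as in Section~\ref{s.cell}. The solution of~\eqref{e.hom} is given by the Hopf-Lax formula
\[
u(x,t)=\min_{y\in\Rd}\Big(u_0(y)+t\overline L\Big(\frac{x-y}t\Big)\Big),
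\]
where $\overline L$ is the Legendre transform of $\bH$.

\begin{proof}[{\bf Proof of Theorem~\ref{t.time}}]
Put $\theta:=\ep^{1/3}\ell^{7/2}$ and $m_q(x):=q\cdot x+w^\ep(x,q)+\bH(q)$. We claim that, for all $R,R',\kappa>0$, almost surely for all small $\ep$,
\begin{equation}\label{e.rq}
\sup_{B_R}|w^\ep(\cdot,q)+\bH(q)|\leq r(q):=\kappa|q-p|^2+\theta^2\quad\mbox{for all }|q|\leq R'.
\end{equation}
For $q$ away from $p$ this follows from Lemma~\ref{l.qual}. For $q$ near $p$, use Proposition~\ref{p.rate} with the Borel-Cantelli lemma along $\ep=1/n$, interpolate by~\eqref{e.cont}, and note that
\[
C\ell^5(\ep|q-p|)^{1/2}\leq\kappa|q-p|^2+C_\kappa\ell^{20/3}\ep^{2/3}.
\]

We will run diffusions with generators $\ep a\Delta-b\cdot D$ from $x_0$, where $b$ is $D_pH$ evaluated at $Dm_p$ or at $Du^\ep$. These drifts are bounded. Fix $R$ so large that such a diffusion leaves $B_R$ before time $t_0$ with probability at most $\ep$.

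\emph{Step 1. The upper bound.} Let $y_0$ be a minimizer in the Hopf-Lax formula at $(x_0,t_0)$. Use $y_0+h$ and $y_0$ as competitors for $u(x_0+h,t_0)$. This shows that $Du_0(y_0)=p$ and $p\in\partial\overline L((x_0-y_0)/t_0)$. Hence
\[
y_0=x_0-t_0D\bH(p),\qquad u(x_0,t_0)=u_0(y_0)+p\cdot(x_0-y_0)-t_0\bH(p).
\]
Let $X$ be the diffusion associated with $m_p$. Apply the rescaled form of~\eqref{e.path} with $f=m_q$ and $q=p\pm\theta e_i$. By~\eqref{e.rq}, with probability at least $1-C\ep$,
\[
(p-q)\cdot(X_{t_0}-x_0)\leq t_0\big(\bH(q)-\bH(p)\big)+C\theta^2.
\]
By~\eqref{e.curv}, this means that $|X_{t_0}-y_0|\leq C\theta$.

By convexity, $Z:=u^\ep-m_p+t\bH(p)$ satisfies $Z_t-\ep a\Delta Z+b\cdot DZ\leq\theta^2$ in $B_R\times(0,t_0]$. It is bounded there, and
\[
Z(y,0)\leq u_0(y_0)-p\cdot y_0+C|y-y_0|^2+\theta^2.
\]
It\^o's formula gives $Z(x_0,t_0)\leq u_0(y_0)-p\cdot y_0+C\theta^2$. Therefore $u^\ep(x_0,t_0)\leq u(x_0,t_0)+C\theta^2$.

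\emph{Step 2. The lower bound.} Since $u(\cdot,t_0)$ is Lipschitz and twice differentiable at $x_0$, there is $\kappa'>0$ such that
\[
u(x,t_0)+p\cdot(x_0-x)+\frac{|x-x_0|^2}{4\kappa'}\geq u(x_0,t_0)\quad\mbox{for all }x\in\Rd.
\]
The Legendre transform of $t_0\bH+\kappa'|\cdot-p|^2$ is the infimal convolution of the transforms of the two terms. With the Hopf-Lax formula, this gives for every $y$ that
\begin{equation}\label{e.dual}
u_0(y)+\max_q\big(q\cdot(x_0-y)-t_0\bH(q)-\kappa'|q-p|^2\big)\geq u(x_0,t_0).
\end{equation}
For $y\in B_R$ the maximum is attained in a fixed ball $B_{R'}$. Let $\mathcal Q$ be an $\ep$-net of this ball with at most $C\ep^{-d}$ points, and use~\eqref{e.rq} with $\kappa=\kappa'/(2+t_0)$. For $q\in\mathcal Q$, the function
\[
f_q(x,t):=u(x_0,t_0)+m_q(x)-m_q(x_0)+(t_0-t)\big(\bH(q)+r(q)\big)
\]
is a subsolution of~\eqref{e.VHJ} in $B_R\times(0,t_0]$. By~\eqref{e.dual}, $\min_{q\in\mathcal Q}f_q(\cdot,0)\leq u_0+C\theta^2$ in $B_R$. The computation leading to~\eqref{e.exp} shows that
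\[
\Psi:=\sum_{q\in\mathcal Q}\exp\big(\gamma(u^\ep-f_q)/\ep\big)
\]
is a positive supersolution of the linearization of~\eqref{e.VHJ} at $u^\ep$. As $\Psi(\cdot,0)\geq e^{-C\theta^2/\ep}$ in $B_R$, we get $\Psi(x_0,t_0)\geq\frac12e^{-C\theta^2/\ep}$. But $f_q(x_0,t_0)=u(x_0,t_0)$ for every $q$. Hence $u^\ep(x_0,t_0)\geq u(x_0,t_0)-C\theta^2-C\ep\ell$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{c.ldp}}]
Take $u_0(x)=p\cdot x$ and $\ep=1/t$. By the Hopf-Cole transform and the Feynman-Kac formula, the logarithm in the statement equals $-tu^\ep(0,1)$. The function $u^\ep-m_p+t\bH(p)$ of $(x,t)$ solves a linear parabolic equation with bounded drift. Its initial datum and right side are both bounded by $|w^\ep(\cdot,p)+\bH(p)|$. The claim follows from Proposition~\ref{p.rate}, the Borel-Cantelli lemma and~\eqref{e.cont}.
\end{proof}

\section{Optimality in the plane: the proof of Theorem~\ref{t.sharp}}\label{s.sharp}

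Write $\Theta:=2+\tanh$. The equation is isotropic, so $\bH$ is radial. By~\eqref{e.bounds}, $\bH_*\leq-\frac13$ and
\[
\tfrac13(|p|^2-1)\leq\bH(p)\leq|p|^2-1\quad\mbox{for }|p|\geq1.
\]
The upper bound in Theorem~\ref{t.sharp} thus follows from Theorem~\ref{t.cell}.

For the lower bound we apply Lemma~\ref{l.ward} to two solutions whose slopes differ by an angle $\theta$. Their optimal diffusions start together and eventually separate. In the plane, this separation produces an interaction which can be computed. The other side of the identity in Lemma~\ref{l.ward} is at most about $\theta$ times the error, and so the error is at least about $1/\theta$.

Put $t:=1/\delta=1/\ep$ and
\[
\eta:=\ell^{-36},\qquad\theta:=\ell^3t^{-1/3},\qquad L:=\ell^{23}.
\]
Choose $r=1+O(\eta)$ with $\bH(re_1)=\eta$, and let $p:=re_1$ and $\hat p:=(\sqrt{r^2-\theta^2},-\theta)$. We say that an event has \emph{overwhelming probability} if its probability is at least $1-Ce^{-c\ell^2}$.

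\subsection{Two exact solutions}

Let $V:=\eta\Theta(g)$, let $G$ be the Green function of $-\Delta+1+V$ in $\R^2$, and fix a nonzero $\chi\in C_c^\infty(-1,1)$ with $\chi\geq0$. Define
\[
\hat\phi(z):=\int G(z,y)\chi(y_1)e^{\theta y_2}\,dy,\qquad\hat m:=-\log\hat\phi.
\]
In the rest of this section, symbols without a hat refer to the same construction with $\theta$ replaced by $0$. Statements about a single hatted object also apply to its unhatted version.

Comparison with constant potentials gives $ce^{-C|z_1|}\leq e^{-\theta z_2}\hat\phi(z)\leq C$, and the Harnack inequality gives $|D\hat m|\leq C$. For $|z_1|>1$ we have $-\Delta\hat m+|D\hat m|^2=1+V$, which is the equation $-a\Delta\hat m+H(D\hat m,z)=\eta$.

Let $\hat X$ be the diffusion with generator $f\mapsto\hat\phi^{-1}(\Delta-1-V)(\hat\phi f)$. It has drift $-2D\hat m$ and a bounded killing rate supported in $\{|z_1|<1\}$. Its occupation density from $y$ is
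\[
\hat\Gamma_y(z)=G(y,z)\hat\phi(z)/\hat\phi(y).
\]
The function $\psi=\hat m+\theta z_2$ satisfies~\eqref{e.lyap}, because the generator maps $e^\psi$ to $-(1+V-\theta^2)e^\psi$. In particular, $\hat X$ survives to time $s$ with probability at most $Ce^{C|y_1|-s/2}$. The derivative of $\hat m(y)$ with respect to $V$ is $\hat\Gamma_y$. Hence~\eqref{e.bracket} holds for any two values of $m$ or $\hat m$, with the corresponding occupation measures and with $\alpha=\eta\Theta'(g)$. Note also that $\hat m(z)+\theta z_2$ is stationary under translations parallel to $e_2$.

Fix $x:=te_1$ and write $\Gamma:=\Gamma_x$, $\hat\Gamma:=\hat\Gamma_x$ and $\rho:=\hat\Gamma/\Gamma$. Then $\rho$ is the constant multiple of $\hat\phi/\phi$ with $\rho(x)=1$, and
\begin{equation}\label{e.rho}
\Delta\rho-2Dm\cdot D\rho=0\quad\mbox{in }\{z_1>1\}.
\end{equation}
By~\eqref{e.occ} and the Harnack inequality, $\hat\Gamma\leq C$ and $|D\hat\Gamma|\leq C\hat\Gamma$ outside $B_1(x)$. In $B_1(x)$ we have $\hat\Gamma\leq C\log(2/|z-x|)$ and $|D\hat\Gamma|\leq C/|z-x|$. Since $G$ decays exponentially, we may fix $K\geq4$ such that $\hat\Gamma(z)\leq e^{-c|z|}$ for $|z|\geq Kt/2$.

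We first relate these solutions to the cell problem.

\begin{lem}\label{l.link}
For each $K'$ there is $C$ such that, for $z\in B_{K't}$ with $z_1\geq1$,
\[
|\hat m(z)-\hat p\cdot z|\leq C+Ct\sup_{B_{Ct}}|\lambda_\delta(\cdot,\hat p)-\eta|.
\]
\end{lem}

\begin{proof}
Write $\lambda=\lambda_\delta(\cdot,\hat p)$, which is nonnegative by~\eqref{e.bounds}. The function $f(z):=\hat p\cdot z+t(\eta-\lambda(z))$ solves $-\Delta f+|Df|^2=1+\lambda\Theta(g)$. In $\{z_1>1\}$, the difference $Z:=\hat m-f$ therefore satisfies
\[
-\Delta Z+2Df\cdot DZ\leq(\eta-\lambda)\Theta(g)\leq-\Delta Z+2D\hat m\cdot DZ.
\]
It grows at most linearly, and $|Z|\leq C+t|\lambda-\eta|$ on $\{z_1=1\}$. In this half-plane, the diffusions with drifts $-2Df$ and $-2D\hat m$ satisfy~\eqref{e.lyap} with $\psi=f+\theta z_2$ and $\psi=\hat m+\theta z_2$ respectively. Both of these functions are at least $-Ct$ there. So the exit times exceed $s$ with probability at most $e^{Ct-s/2}$, and It\^o's formula gives the claim.
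\end{proof}

\begin{lem}\label{l.good}
There is a constant $C_0$ such that, with $L_0:=C_0\ell$, the following hold with overwhelming probability.
\begin{enumerate}
\item[(a)] $|Dm-e_1|+|D\hat m-e_1|\leq C\eta\ell^2$ in $B_{t^{3/2}}\cap\{z_1\geq5\}$.
\item[(b)] If $y\in B_{2Kt}$ and $y_1\geq1$, then $|\hat m(y)-\hat p\cdot y|\leq C\ell^5t^{1/3}$. With probability at least $1-t^{-20}$, the path $\hat X$ started at $y$ stays within distance $C\ell^{5/2}t^{2/3}$ of the line $y+\R\hat p$.
\item[(c)] If $z\in B_{2Kt}$, $z_1\geq t/4$, $|z-x|\geq L$ and $\Gamma(z)\geq t^{-10}$, then $|D\Gamma(z)|\leq C\ell^{-11}\Gamma(z)$.
\item[(d)] If $z\in B_{Kt}$ and $z_1\geq t/3$, then
\[
\sup_{B_1(z)}|D\rho|\leq C\big(\rho(z+L_0e_2)-\rho(z-L_0e_2)\big)+Ct^{-10}\rho(z).
\]
\end{enumerate}
\end{lem}

\begin{proof}
\emph{(a)} Lemma~\ref{l.two} gives $|\{\hat m(y),\hat m(y')\}_{e_2}|\leq C\eta^2\ell^2$ for $y,y'\in B_{2t^2}$, in every environment. We repeat the moment computation of Proposition~\ref{p.growth} and take a union bound over a fine net. Since $\theta\leq\eta$, we get with overwhelming probability
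\[
|\hat m(y+se_2)-\hat m(y)|\leq C\eta\ell^2\quad\mbox{for }y\in B_{t^2},\ |s|\leq1.
\]
Let $z$ be as in~(a) and $z'\in B_2(z)$. Represent $\hat\phi(z')$ by the Feynman-Kac formula, stopping Brownian motion on the line $\{y_1=z_1-3\}$. The potential is $1+O(\eta)$. Within $B_{t^2}$, the boundary values are $\hat\phi(z-3e_1)\exp\big(O(\eta\ell^2(1+|y_2-z_2|))\big)$. Paths leaving $B_{t^2}$ contribute at most $e^{-ct^2}$, whereas $\hat\phi(z)\geq e^{-Ct^{3/2}}$. Therefore
\[
\hat\phi(z')=\hat\phi(z)e^{-(z_1'-z_1)}\big(1+O(\eta\ell^2)\big),
\]
and the interior gradient estimate gives~(a).

\emph{(b)} By Lemma~\ref{l.link} and Proposition~\ref{p.rate}, the first assertion holds in $B_{K't}\cap\{z_1\geq1\}$ for any fixed $K'$. For $z_1\leq1$ we have $\hat m(z)\geq\hat p\cdot z-C$. For $|q|=r$, let $f_q(z):=q\cdot z+t(\eta-\lambda_\delta(z,q))$. Then $(\Delta-1-V)e^{-f_q}=(\lambda_\delta(\cdot,q)-\eta)\Theta(g)e^{-f_q}$, so
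\[
\exp\Big((\hat m-f_q)(\hat X_s)+\int_0^s\big((\eta-\lambda_\delta(\cdot,q))\Theta(g)\big)(\hat X_{s'})\,ds'\Big)
\]
is a supermartingale. Except with probability $e^{-ct}$, the path lives for a time at most $Ct$ and stays in $B_{Ct}$. The maximal inequality then gives, with probability at least $1-t^{-21}$,
\[
(\hat p-q)\cdot(\hat X_s-y)\leq C\ell^5t^{1/3}\quad\mbox{for all }s.
\]
Take for $q$ the two rotations of $\hat p$ by the angles $\pm\ell^{5/2}t^{-1/3}$.

\emph{(c)} Let $U(z')$ be the constant multiple of $G(x,z')e^{-z_1'}$ with $U(z)=\Gamma(z)$. By~(a), $U\leq C$ in $B_{L/2}(z)$, and there $\Delta U+2\partial_1U=VU$. Let $\tilde U$ be the result of applying the semigroup of $\Delta+2\partial_1$ for the time $L/10$ to $U\mathbf 1_{B_{L/2}(z)}$. The Feynman-Kac formula gives
\[
U=(1+O(\eta L))\tilde U+O(e^{-cL})\quad\mbox{in }B_2(z).
\]
Differentiate the Gaussian kernel and split the integral at distance $C(\ell L)^{1/2}$ from its center. This gives $|D\tilde U|\leq C(\ell/L)^{1/2}\tilde U+t^{-11}$. Hence $\osc_{B_2(z)}U\leq C\ell^{-11}U(z)$. The gradient estimate and~(a) yield~(c).

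\emph{(d)} Let $y,y'\in B_{2Kt}\cap\{z_1\geq t/4\}$ satisfy $|y'-y-L_0e_2|\leq2$. We claim that
\begin{equation}\label{e.mono}
\rho(y)\leq(1+Ct^{-10})\rho(y').
\end{equation}
Run $\hat X$ from $y$ and, independently, $X$ from $y'$, until they reach $\{z_1=t/8\}$. We first show that the paths intersect with probability at least $1-Ct^{-20}$. By~(a), with this probability both displacements remain within $C\ell+s/2$ of $-2se_1$ at all times $s$. So the last visit of each path to the line $\{z_1=y_1-3\}$ is within distance $C\ell$ of its starting point. If $C_0$ is large, the last visit of $\hat X$ is below that of $X$. On $\{z_1=t/8\}$ the order is reversed, by~(b) and because $\theta t\gg\ell^{5/2}t^{2/3}$. Thus the paths cross in the strip between the two lines.

Now suppose that $\rho(y)=A^2\rho(y')$ with $A>1$. Both $\rho(X_s)$ and $1/\rho(\hat X_s)$ are positive local martingales. Hence $X$ stays in $\{\rho<A\rho(y')\}$ with probability at least $1-1/A$, and $\hat X$ stays in $\{\rho>A\rho(y')\}$ with probability at least $1-1/A$. When both happen, the paths are disjoint. So $(1-1/A)^2\leq Ct^{-20}$, which proves~\eqref{e.mono}.

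Apply~\eqref{e.mono} to the pairs $(z-L_0e_2,y)$ and $(y,z+L_0e_2)$ with $y\in B_2(z)$. This bounds $\osc_{B_2(z)}\rho$ by the right side of~(d). The gradient estimate for~\eqref{e.rho} completes the proof.
\end{proof}

By~(a), the ratios $\rho(z\pm L_0e_2)/\rho(z)$ in~(d) lie in $[\frac12,2]$. Dividing~(d) by $\rho(z)$ therefore gives
\[
\sup_{B_1(z)}|D\log\rho|\leq C\big(\log\rho(z+L_0e_2)-\log\rho(z-L_0e_2)\big)+Ct^{-10}.
\]
Integrate in $z_2$. The right side telescopes, and~(b) gives, for $|z_1-t|\leq t/2$,
\begin{equation}\label{e.TV}
\frac1t\int_{-t}^t\sup_{B_1(z)}|D\log\rho|\,dz_2\leq C\ell\theta.
\end{equation}
Call a quantity \emph{negligible} if its absolute value is at most $\ell^C(\sup_{B_{3L}(x)}|D\log\rho|+t^{-1})$. The field $D\log\rho=Dm-D\hat m$ is bounded and vertically stationary. So~\eqref{e.TV} shows that negligible quantities have expectation $O(t^{-1/4})$.

\subsection{The interaction of two separating diffusions}

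\begin{lem}\label{l.force}
There is $c_1>0$ such that $\E\big[\{m(x),\hat m(x)\}_{e_2}\big]=(c_1+o(1))\eta^2$ as $t\to\infty$.
\end{lem}

\begin{proof}
The bracket is always bounded by $Ct^2$, so we may work on events of overwhelming probability, including that of Lemma~\ref{l.good}. We write $\simeq$ and $\lesssim$ for equality and inequality up to a negligible term. Set
\[
I:=\int_{\R^2}\Gamma^2\partial_2\rho,\qquad J:=\int_{\R^2}\Gamma^2|D\rho|=\int_{\R^2}\Gamma\hat\Gamma\,|D\log\rho|.
\]

\emph{Step 1. Localization.} In $\{z_1\leq2t/3\}$, the two tubes from $x$ given by~(b) are at distance at least $c\theta t$ from each other. By~\eqref{e.occ} and the Harnack inequality, each of $\Gamma$ and $\hat\Gamma$ is at most $Ct^{-20}$ at distance more than $1$ from its own tube. Hence the following sets contribute negligibly to $J$:
\[
\{z_1\leq2t/3\},\qquad\{|z|\geq Kt/2\},\qquad B_{3L}(x),\qquad\{\Gamma\leq2t^{-9}\}.
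\]
We may therefore restrict the integrals to
\[
S:=\big\{z\in B_{Kt}:z_1\geq t/2,\ |z-x|\geq2L,\ \Gamma(z)\geq t^{-9}\big\}.
\]
By~(c),
\begin{equation}\label{e.slow}
\Gamma(z+h)=\big(1+O(\ell^{-11}|h|)\big)\Gamma(z)\quad\mbox{for }z\in S,\ |h|\leq C\ell^8.
\end{equation}
For such $h$, the complement of $S+h$ is also contained in the union of the four sets above. So the integrals may equally be restricted to $S+h$.

Multiply~(d) by $\Gamma^2$, write the difference on its right side as $\int_{-L_0}^{L_0}\partial_2\rho(z+se_2)\,ds$, and integrate over $S$. By~\eqref{e.slow}, we get $J\lesssim CL_0(|I|+\ell^{-11}L_0J)$, and so
\begin{equation}\label{e.JI}
J\lesssim C\ell|I|.
\end{equation}

\emph{Step 2. The value of $I$.} Consider the probability currents
\[
j:=-D\Gamma-2\Gamma Dm,\qquad\hat\jmath:=-D\hat\Gamma-2\hat\Gamma D\hat m=\rho j+\Gamma D\rho.
\]
In $\{z_1>1\}$, the divergence of each is the unit mass at $x$. Their difference is divergence free, has at most a logarithmic singularity at $x$, and decays exponentially. It thus has a continuous stream function $\Phi$ which vanishes at infinity, with $\partial_2\Phi=(\hat\jmath-j)_1$ and $\partial_1\Phi=-(\hat\jmath-j)_2$. We have
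\[
j\cdot D\Phi=-\Gamma(j_1\partial_2\rho-j_2\partial_1\rho).
\]
In $S$, (a) and~(c) give $j=-2\Gamma(e_1+O(\ell^{-11}))$. Therefore
\[
\int_{\{z_1>t/2\}}j\cdot D\Phi\simeq2I+O(\ell^{-11}J).
\]
We also compute this integral by the divergence theorem. Let $F(s):=-\int_{-\infty}^sj_1(t/2,s')\,ds'$, and define $\hat F$ in the same way from $\hat\jmath$. Then $F(\infty)=1$, and $\Phi=F-\hat F$ on $\{z_1=t/2\}$. Hence
\[
\int_{\{z_1>t/2\}}j\cdot D\Phi=\int(F-\hat F)\,dF-\Phi(x)=\frac12-\int\hat F\,dF-\Phi(x).
\]
Split $\int\hat F\,dF$ at a point midway between the two tubes. Below this point $\hat F=O(t^{-19})$. Above it, $dF$ has total variation $O(t^{-19})$. Since $F$ and $\hat F$ have total variation at most $Ct$, this integral is negligible.

Next, $\Phi(x)=\int_0^\infty(\hat\jmath-j)_2(x+se_1)\,ds$. The range $s\leq L$ is negligible because $\hat\jmath-j=(\rho-1)j+\Gamma D\rho$. The range $s\geq L$ is negligible because both currents are $O(e^{-cs})$ there, by~(a) and the decay of $G$. We conclude that $2I\simeq\frac12+O(\ell^{-11}J)$. With~\eqref{e.JI}, this gives
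\begin{equation}\label{e.I}
J\lesssim C\ell,\qquad I\simeq\tfrac14+O(\ell^{-10}).
\end{equation}

\emph{Step 3. Averaging.} By~\eqref{e.bracket} and antisymmetry,
\[
\{m(x),\hat m(x)\}_{e_2}=\frac12\iint\alpha(z)\alpha(z')\,\partial_2\cR(z-z')\,\Gamma(z)\Gamma(z')\big(\rho(z')-\rho(z)\big)\,dz\,dz'.
\]
Write the difference of $\rho$ as an integral along the segment and use~\eqref{e.slow}. We obtain
\begin{equation}\label{e.M}
\{m(x),\hat m(x)\}_{e_2}\simeq\frac{\eta^2}2\Big(\int_S\Gamma^2M\cdot D\rho+O(\ell^{-11}J)\Big),
\end{equation}
where
\[
M(z):=-\int_0^1\!\!\int\Theta'\big(g(z+(1-s)h)\big)\,\Theta'\big(g(z-sh)\big)\,\partial_2\cR(h)\,h\,dh\,ds.
\]
The field $M$ is bounded and stationary, and has a finite range of dependence. The covariance $\cR$ is radial and radially nonincreasing, and $\E[\Theta'(g(0))\Theta'(g(h))]$ is positive and radial in $h$. Hence $\E M=c_2e_2$ for some $c_2>0$.

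Let $P_s$ be the semigroup of $\Delta-2\partial_1$, and put $T:=\ell^8$. The kernel of $P_T$ has $L^2$ norm $C\ell^{-4}$. Apply Hoeffding's inequality to finitely many families of well-separated unit squares, and take a union bound. With overwhelming probability,
\[
P_T^*M=c_2e_2+O(\ell^{-3})\quad\mbox{in }B_{2Kt}.
\]
Let $f:=\Delta\rho-2\partial_1\rho$. We have $|f|\leq C\rho$ everywhere, and $|f|\leq C\eta\ell^2|D\rho|$ in the region of~(a), by~\eqref{e.rho}. Duhamel's formula reads
\[
D\rho=P_TD\rho-\int_0^TDP_sf\,ds.
\]
Since $\log\rho$ is Lipschitz, the kernels may be truncated at distance $CT$ with an error $O(t^{-10}\rho)$. The kernel of $\int_0^TDP_s\,ds$ has $L^1$ norm at most $C\ell^4$. Insert this formula in~\eqref{e.M}, and use~\eqref{e.slow} to move $\Gamma^2$ across the kernels. This gives
\[
\int_S\Gamma^2M\cdot D\rho\simeq\int_S\Gamma^2(P_T^*M)\cdot D\rho+O\big((\ell^{-3}+\eta\ell^6)J\big)\simeq c_2I+O(\ell^{-3}J).
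\]
By~\eqref{e.I} and~\eqref{e.M}, the lemma holds with $c_1=c_2/8$.
\end{proof}

\begin{proof}[{\bf Proof of the lower bound in Theorem~\ref{t.sharp}}]
Apply Lemma~\ref{l.ward} in the direction $e_2$ to the pair $(m(x)-rt,\,\hat m(x))$ and to the pair $(m(x)-rt,\,m(x))$. The second bracket vanishes by antisymmetry. Subtracting the two identities and using Lemma~\ref{l.force}, we get
\[
\E\big[(m(x)-rt)\big(\partial_2\log\rho(x)-\theta\big)\big]=\E\big[\{m(x),\hat m(x)\}_{e_2}\big]\geq c\eta^2.
\]
By vertical stationarity, the left side is unchanged if both factors are evaluated at $x+se_2$. Average over $|s|\leq t$. Bound the first factor by Lemma~\ref{l.link} and the average of the second by~\eqref{e.TV}. The event on which~\eqref{e.TV} fails contributes $O(t^{-1})$. We obtain
\[
c\eta^2\leq C\ell\theta\Big(1+t\,\E\Big[\sup_{B_{Ct}}|\lambda_\delta(\cdot,p)-\bH(p)|\Big]\Big).
\]
Now $\ell\theta\ll\eta^2$, and $B_{Ct}$ is covered by a bounded number of translates of $B_t$. By stationarity,
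\[
\E\Big[\sup_{B_1}\big|w^\ep(\cdot,p)+\bH(p)\big|\Big]\geq\frac{c\eta^2}{\ell\theta t}=c\,\ep^{2/3}|\log\ep|^{-76}.
\]
Since $1\leq|p|\leq2$, the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} S. Armstrong and A. Bou-Rabee, \emph{Fluctuation bounds for rotationally invariant first-passage percolation}, arXiv:2610.42124.

\bibitem{AC} S. N. Armstrong and P. Cardaliaguet, \emph{Quantitative stochastic homogenization of viscous Hamilton-Jacobi equations}, Comm. Partial Differential Equations 40 (2015).

\bibitem{ACS} S. N. Armstrong, P. Cardaliaguet and P. E. Souganidis, \emph{Error estimates and convergence rates for the stochastic homogenization of Hamilton-Jacobi equations}, J. Amer. Math. Soc. 27 (2014).

\bibitem{AT} S. N. Armstrong and H. V. Tran, \emph{Stochastic homogenization of viscous Hamilton-Jacobi equations and applications}, Anal. PDE 7 (2014); arXiv:1310.1749.

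\bibitem{AD} A. Auffinger and M. Damron, \emph{A simplified proof of the relation between scaling exponents in first-passage percolation}, Ann. Probab. 42 (2014).

\bibitem{BK} Y. Bakhtin and K. Khanin, \emph{On global solutions of the random Hamilton-Jacobi equations and the KPZ problem}, Nonlinearity 31 (2018).

\bibitem{BSS} R. Basu, V. Sidoravicius and A. Sly, \emph{Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier}, arXiv:2604.01214.

\bibitem{Bo} V. I. Bogachev, \emph{Gaussian Measures}, Amer. Math. Soc., 1998.

\bibitem{Ch} S. Chatterjee, \emph{The universal relation between scaling exponents in first-passage percolation}, Ann. of Math. 177 (2013).

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{GQ} Y. Gu and J. Quastel, \emph{Integration by parts and invariant measure for KPZ}, arXiv:2409.08465.

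\bibitem{KPZ} M. Kardar, G. Parisi and Y.-C. Zhang, \emph{Dynamic scaling of growing interfaces}, Phys. Rev. Lett. 56 (1986).

\bibitem{KRV} E. Kosygina, F. Rezakhanlou and S. R. S. Varadhan, \emph{Stochastic homogenization of Hamilton-Jacobi-Bellman equations}, Comm. Pure Appl. Math. 59 (2006).

\bibitem{LU} O. A. Ladyzhenskaya and N. N. Ural'tseva, \emph{Linear and Quasilinear Elliptic Equations}, Academic Press, 1968.

\bibitem{LS} P.-L. Lions and P. E. Souganidis, \emph{Homogenization of ``viscous'' Hamilton-Jacobi equations in stationary ergodic media}, Comm. Partial Differential Equations 30 (2005).

\bibitem{LTY} Z. Liu, H. V. Tran and Y. Yu, \emph{Sharp global and almost everywhere convergence rates for periodic homogenization of viscous quadratic Hamilton-Jacobi equations}, arXiv:2604.19948.

\bibitem{MN} I. Matic and J. Nolen, \emph{A sublinear variance bound for solutions of a random Hamilton-Jacobi equation}, J. Stat. Phys. 149 (2012).

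\bibitem{NP} C. M. Newman and M. S. T. Piza, \emph{Divergence of shape fluctuations in two dimensions}, Ann. Probab. 23 (1995).

\bibitem{Sz} A.-S. Sznitman, \emph{Distance fluctuations and Lyapounov exponents}, Ann. Probab. 24 (1996).

\bibitem{LG} \emph{KPZ and Edwards-Wilkinson scale fluctuation bounds for a generalized class of lattice growth models}, preprint, arXiv:2612.24334.

\end{thebibliography}

\end{document}
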